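\documentclass[a4paper,12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ud}{\,\mathrm{d}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\T{\mathbf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\radem}{\mathbf{r}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\LPR}[1]{\mathit{LPR}_{#1}}
\newcommand{\Norm}[2]{\|#1\|_{#2}}
\newcommand{\BNorm}[2]{\Big\|#1\Big\|_{#2}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\ave}[2]{\langle #1\rangle_{#2}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[The Littlewood--Paley--Rubio de Francia property]
{The Littlewood--Paley--Rubio de Francia property for arbitrary intervals:
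Hilbert spaces, Banach lattices and a counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and results}

Throughout, $X$ is a complex Banach space with norm $|\cdot|_X$, and
$L^p_X$ is the Bochner space over the circle $\T=\R/\Z$. We write
$e_n(t)=e^{2\pi int}$ and $S_If=\sum_{n\in I}\hat f(n)e_n$. The length
$|I|$ of an interval $I\subset\Z$ is the number of its elements. With a
finite family $\{I_j\}$ of disjoint finite intervals we associate the
operator
\[
  Gf=\sum_j\radem_jS_{I_j}f,
\]
where the $\radem_j$ are independent random signs on a probability space
$\Omega$. The values of $Gf$ lie in the space $\Rad X$ of Rademacher
sums, to which we give the norm of $L^2_X(\Omega)$. By Kahane's
inequality, any other finite exponent would serve equally well.

For scalar functions, J.~L.\ Rubio de Francia \cite{RdF} proved that
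\begin{equation}\label{eq:LPR}
  \Norm{Gf}{L^p_{\Rad X}}\leq C\Norm{f}{L^p_X}
\end{equation}
for $2\leq p<\infty$, with $C$ independent of the intervals. Following
E.~Berkson, T.~A.\ Gillespie and J.~L.\ Torrea \cite{BGT}, a space $X$
for which the same is true is said to have $\LPR{p}$. The corresponding
inequality on $\R$ defines the same class of spaces \cite{GT}, so we work
on $\T$ only. We shall use three variants of \eqref{eq:LPR}, each required
uniformly over all families of intervals:
\begin{itemize}
\item $\LPR{p}(w)$: both norms are taken with respect to $w(t)\ud t$;
\item $\LPR{\infty}$: $G$ is bounded from $L^\infty_X$ to the Orlicz
  space $\exp L_{\Rad X}$;
\item $\LPR{\infty,1}$: $G$ is bounded from $L^\infty_X$ to $L^1_{\Rad X}$.
\end{itemize}

T.~P.\ Hyt\"onen, J.~L.\ Torrea and D.~V.\ Yakubovich \cite{HTY} settled
the case of intervals of equal length. Under this restriction, each of
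the above properties (with $2\leq p<\infty$, and $w$ ranging over the
Muckenhoupt class $A_{p/2}$) holds exactly when $X$ is a UMD space with
type $2$. These two conditions are therefore necessary for each of the
unrestricted properties.

For arbitrary intervals, D.~Potapov, F.~Sukochev and Q.~Xu \cite{PSX}
showed that $\LPR{r}$ implies $\LPR{p}$ for $r\leq p<\infty$. They also
showed that a Banach lattice has $\LPR{p}$ for all $p\in(2,\infty)$ if
its $2$-concavification $X_{(2)}$ is a UMD Banach space; see A.~Amenta,
E.~Lorist and M.~Veraar \cite{ALV} for an approach by extrapolation. Two
questions are recorded in \cite{PSX}: are UMD and type $2$ sufficient for
$\LPR{p}$, and is $\LPR{p}$ independent of $p\in[2,\infty)$? The first is
still listed as open in the recent paper of D.~Chen and G.~Hong \cite{CH},
who give a counterexample to its analogue for Vilenkin systems.

Both questions have a negative answer, by our first result.

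\begin{theorem}\label{thm:two}{\bf (Case of $p=2$.)}
For a Banach space $X$, the following are equivalent:
\begin{itemize}
\item $X$ is isomorphic to a Hilbert space,
\item $X$ has $\LPR{2}$,
\item for some infinite set $\Lambda\subset\N$, inequality \eqref{eq:LPR}
  with $p=2$ holds uniformly over the families whose lengths all belong
  to $\Lambda$,
\item $\ell^2(X)$ has $\LPR{p}$ for some $p\in[2,\infty)$,
\item $\ell^2(X)$ has $\LPR{\infty,1}$.
\end{itemize}
\end{theorem}

In particular $\ell^q$, $2<q<\infty$, has $\LPR{q}$ (by Fubini's theorem)
but not $\LPR{2}$. Moreover, the restriction on the lengths in \cite{HTY}
cannot be relaxed in any essential way.

\begin{corollary}\label{cor:counter}
For $2<q<\infty$, the space $\ell^2(\ell^q)$ is a UMD space with type $2$
which has $\LPR{p}$ for no $p\in[2,\infty]$. Given $p\in[2,\infty)$ and
$\Lambda\subset\N$, the conditions UMD and type $2$ imply \eqref{eq:LPR}
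for the families with lengths in $\Lambda$ if and only if $\Lambda$ is
finite.
\end{corollary}

For Banach lattices we identify the missing condition. Let $E_k$ be the
operator of averaging over the dyadic arcs of length $2^{-k}$. A Banach
lattice $Z$ has the \emph{Hardy--Littlewood property} of
J.~Garc\'ia-Cuerva, R.~Mac\'ias and J.~L.\ Torrea \cite{GMT} if
\begin{equation}\label{eq:HL}
  \BNorm{\bigvee_{k=0}^n|E_kv|}{L^s_Z}\leq C\Norm{v}{L^s_Z},
  \qquad n=0,1,2,\ldots,
\end{equation}
for some $s\in(1,\infty)$. It then holds for all such $s$; see
\cite{GMT,HL}.

\begin{theorem}\label{thm:lattice}{\bf (Case of lattices.)}
For a Banach lattice $X$, the following are equivalent:
\begin{itemize}
\item $X$ is a UMD space with type $2$, and $(X_{(2)})^*$ has the
  Hardy--Littlewood property,
\item $X$ has $\LPR{p}(w)$ for all $p\in(2,\infty)$ and all $w\in A_{p/2}$,
\item $X$ has $\LPR{p}$ for some $p\in[2,\infty)$,
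\item $X$ has $\LPR{\infty}$,
\item $X$ has $\LPR{\infty,1}$.
\end{itemize}
\end{theorem}

Together, Theorems \ref{thm:two} and \ref{thm:lattice} determine the
lattices with $\LPR{p}$ for every $p$. A lattice is UMD exactly when both
it and its dual have the Hardy--Littlewood property (a theorem of
J.~Bourgain and Rubio de Francia; see \cite[Theorem~3.3]{DKK}). Thus one
half of the hypothesis of \cite{PSX} is necessary, and we remove the
other half.

Much of Theorem \ref{thm:lattice} survives without a lattice structure.
Let $q(X)$ be the infimum of those $q\in[2,\infty]$ for which $X$ has
cotype $q$.

\begin{theorem}\label{thm:general}{\bf (Case of general spaces.)}
For a Banach space $X$, the following are equivalent:
\begin{itemize}
\item $q(X)<\infty$, and $X$ has $\LPR{p}(w)$ for all
  $p\in(q(X),\infty)$ and all $w\in A_{p/q(X)}$,
\item $X$ has $\LPR{p}$ for some $p\in[2,\infty)$,
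\item $X$ has $\LPR{\infty}$,
\item $X$ has $\LPR{\infty,1}$.
\end{itemize}
\end{theorem}

We do not obtain a geometric characterization for $p>2$ outside the class
of lattices; see Section \ref{sec:remarks}.

Our first two theorems have close relatives in the theory of stochastic
convolutions. There, the Hardy--Littlewood property of $(X_{(2)})^*$ and
the example $\ell^2(\ell^4)$ occur in the work of J.~van Neerven,
M.~Veraar and L.~Weis \cite{NVW}. The same authors and E.~Lorist
\cite[Theorem~4.9]{LNVW} proved that the relevant $R$-boundedness
condition with exponent $2$ holds only in Hilbert spaces. We do not use
these results, but the obstruction that we find for Fourier projections
is of the same nature.

Section \ref{sec:nec} contains the proofs of Theorem \ref{thm:two}, of
Corollary \ref{cor:counter} and of the necessity of the Hardy--Littlewood
property. Its sufficiency is shown in Section \ref{sec:suff}. Changes of
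exponent and weights are treated in Section \ref{sec:general}, which
completes the proofs of Theorems \ref{thm:lattice} and \ref{thm:general}.
For standard facts on UMD, type and cotype we refer to \cite{HNVW}.

\section{The necessary conditions}\label{sec:nec}

Two properties of the norm of $\Rad X$ will be used constantly. It does
not increase when some terms of the sum are deleted. It increases by a
factor of at most $2\max|z_j|$ when the terms are multiplied by complex
numbers $z_j$ (Kahane's contraction principle).

Put $D_L=\sum_{0\leq n<L}e_n$. The Fej\'er kernel $F_L=|D_L|^2/L$ has
integral $1$, and
\begin{equation}\label{eq:Fejer}
  F_L(t)=\frac{\sin^2\pi Lt}{L\sin^2\pi t}\geq\frac{4L}{\pi^2},
  \qquad |t|\leq\frac1{2L}.
\end{equation}

\begin{lemma}\label{lem:Hilbert}
Let $\Lambda\subset\N$ be infinite, and let \eqref{eq:LPR} hold with
$p=2$ for all families with lengths in $\Lambda$. Then $X$ is isomorphic
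to a Hilbert space.
\end{lemma}

\begin{proof}
By S.~Kwapie\'n's theorem \cite{Kw}, it is enough to prove cotype $2$ and
type $2$. Let $x_1,\ldots,x_n\in X$. Pick $L_1,\ldots,L_n\in\Lambda$ with
$L_{k+1}\geq2L_k$, and let $N$ be their product. For signs $\eps_k$, put
\[
  f=N^{-1/2}D_N\sum_{k=1}^n\eps_ke_{kN}x_k.
\]
We form a family of intervals by cutting each $[kN,(k+1)N)$ into $N/L_k$
pieces of length $L_k$. For such a piece $I=[a,a+L_k)$ we have
$S_If=\eps_kN^{-1/2}e_aD_{L_k}x_k$. Keeping only the pieces that belong
to one value of $k$, we get
\[
  |Gf(t)|_{\Rad X}^2\geq F_{L_k}(t)\,|x_k|_X^2,\qquad k=1,\ldots,n.
\]
Integrate the $k$th inequality over $(1/(4L_k),1/(2L_k)]$. These arcs are
disjoint, so \eqref{eq:Fejer} gives
\[
  \frac1{\pi^2}\sum_k|x_k|_X^2\leq\Norm{Gf}{L^2_{\Rad X}}^2
  \leq C^2\int_\T F_N(t)\Big|\sum_k\eps_ke_{kN}(t)x_k\Big|_X^2\ud t.
\]
The average of the right side over the signs is at most
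$4C^2|\sum_k\radem_kx_k|_{\Rad X}^2$. Hence $X$ has cotype $2$.

For type $2$ we adapt the Gaussian argument of \cite[Section~2]{HTY}. Fix
$L\in\Lambda$ and $g\in L^2_X$, and apply the hypothesis to $g(Lt)$ and
the intervals $[mL,(m+1)L)$. This shows that all finite sums
$\sum_m\radem_m\hat g(m)$ have norm at most $2C\Norm{g}{L^2_X}$. As $X$
has finite cotype, we may replace the $\radem_m$ by independent standard
complex Gaussian variables $\gamma_m$, at the cost of a constant. Take
$g=\sum_k\phi_kx_k$, where the $\phi_k$ are disjointly supported unit
vectors of $L^2(\T)$. By Parseval's identity, the variables
$\sum_m\gamma_m\hat\phi_k(m)$ are again independent and standard. Thus
$\Exp|\sum_k\gamma_kx_k|_X^2\leq C'\sum_k|x_k|_X^2$, which is type $2$.
\end{proof}

\begin{lemma}\label{lem:ell2}
Fix a family of intervals. If $G$ has norm at most $C$ from $L^\infty$ to
$L^1$ on $\ell^2(X)$-valued functions, then it has norm at most $C$ from
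$L^2_X$ to $L^2_{\Rad X}$.
\end{lemma}

\begin{proof}
For an $X$-valued trigonometric polynomial $f$, consider the
$\ell^2(X)$-valued function $f_N(t)=\big(N^{-1/2}f(t+i/N)\big)_{i=1}^N$.
Then
\[
  |f_N(t)|_{\ell^2(X)}^2=\frac1N\sum_{i=1}^N|f(t+i/N)|_X^2,\qquad
  |Gf_N(t)|_{\Rad\ell^2(X)}^2=\frac1N\sum_{i=1}^N|Gf(t+i/N)|_{\Rad X}^2.
\]
These Riemann sums converge, uniformly in $t$, to the squared $L^2$ norms
of $f$ and $Gf$. Apply the hypothesis to $f_N$ and let $N\to\infty$.
\end{proof}

Theorem \ref{thm:two} follows. Indeed, if $X$ is isomorphic to a Hilbert
space, then $X$ and $\ell^2(X)$ have $\LPR{2}$ by Parseval's identity.
Since $\LPR{p}$ always implies $\LPR{\infty,1}$, all the conditions hold.
Conversely, each of the last four conditions implies the third, by Lemma
\ref{lem:ell2}, and the third implies the first by Lemma
\ref{lem:Hilbert}.

The two lemmas, with $X=\ell^q$, also give the negative assertions of
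Corollary \ref{cor:counter}. If $\Lambda$ is finite, one applies
\cite[Theorem~1.1]{HTY} to each length separately.

We now pass to lattices, and recall some facts from \cite[1.d, 1.f]{LT}.
A Banach lattice $X$ with type $2$ is $2$-convex, and after a renorming
its $2$-convexity constant is $1$. Then $Y=X_{(2)}$ is a real Banach
lattice. Its positive elements are the squares $|x|^2$ of the moduli of
the vectors $x\in X$, and the norm of $|x|^2$ is $|x|_X^2$. The ideal
generated by finitely many vectors can be represented as a space $C(K)$,
in which these operations are pointwise. Hence scalar identities and
inequalities involving squares carry over to trigonometric polynomials
with coefficients in $X$. Finally, since $X$ has finite cotype, the
Khintchine--Maurey inequality gives
\begin{equation}\label{eq:Maurey}
  \Big|\sum_j\radem_jx_j\Big|_{\Rad X}^2\eqsim\Big|\sum_j|x_j|^2\Big|_Y.
\end{equation}

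\begin{lemma}\label{lem:HLnec}
Let a Banach lattice $X$ have $\LPR{p}$ for some $p\in(2,\infty)$. Then
$X$ is a UMD space with type $2$, and $Y^*$ has the Hardy--Littlewood
property.
\end{lemma}

\begin{proof}
The first assertion is contained in \cite[Theorem~1.1]{HTY}. Put $s=p/2$.
For a trigonometric polynomial $g$ we have
$S_{[a,a+L)}g(t)=\int e_a(u)D_L(u)g(t-u)\ud u$, so Parseval's identity
yields
\begin{equation}\label{eq:Parseval}
  \frac1L\sum_{a\in\Z}|S_{[a,a+L)}g|^2=F_L*|g|^2.
\end{equation}

Let $g_0,\ldots,g_n$ be $X$-valued trigonometric polynomials, and let
$L_k=\max(1,2^{k-1})$. For $0\leq i<L_k$, let $\mathcal I_{ki}$ consist
of the intervals $[a,a+L_k)$ with $a\equiv i\pmod{L_k}$ that meet the
spectrum of $g_k$. As in \cite[Lemma~2.2]{HTY}, we choose integers
$N_{ki}$ so that the translates $I+N_{ki}$, $I\in\mathcal I_{ki}$, form a
single disjoint family. We apply \eqref{eq:LPR} to this family and to
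\[
  f=\sum_{k,i}\eps_{ki}L_k^{-1/2}e_{N_{ki}}g_k,
\]
and average over the signs $\eps_{ki}$. By \eqref{eq:Maurey} and
\eqref{eq:Parseval}, the result is
\[
  \BNorm{\sum_kF_{L_k}*|g_k|^2}{L^s_Y}\leq C\BNorm{\sum_k|g_k|^2}{L^s_Y}.
\]
This extends to all $g_k\in L^p_X$, because $g\mapsto|g|^2$ is continuous
from $L^p_X$ to $L^s_Y$. By \eqref{eq:Fejer}, we have
$E_kb\leq\frac{\pi^2}2F_{L_k}*b$ for $b\geq0$. Therefore
\begin{equation}\label{eq:dualDoob}
  \BNorm{\sum_{k=0}^nE_kb_k}{L^s_Y}\leq C\BNorm{\sum_{k=0}^nb_k}{L^s_Y},
  \qquad b_k\geq0.
\end{equation}

It suffices to check \eqref{eq:HL} for $Y^*$-valued $v\geq0$ with
$v=E_nv$. Let $b=E_nb\geq0$ be $Y$-valued. We use the Riesz--Kantorovich
formula for the supremum of functionals on each dyadic arc of length
$2^{-n}$, and then \eqref{eq:dualDoob}:
\[
  \int_\T\Big\langle b,\bigvee_{k=0}^nE_kv\Big\rangle
  =\sup\Big\{\sum_k\int_\T\pair{b_k}{E_kv}:\ b_k\geq0,\ \sum_kb_k=b\Big\}
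  \leq C\Norm{b}{L^s_Y}\Norm{v}{L^{s'}_{Y^*}}.
\]
This is \eqref{eq:HL} for $Y^*$, with the exponent $s'\in(1,\infty)$.
\end{proof}

\section{Proof of the Littlewood--Paley estimate for arbitrary intervals.
Case of lattices}\label{sec:suff}

In this section $X$ satisfies the first condition of Theorem
\ref{thm:lattice}, $Y=X_{(2)}$, $2<p<\infty$ and $s=p/2$. We prove
\eqref{eq:LPR}; by density, $f$ may be taken to be a trigonometric
polynomial.

The proof in \cite{PSX} applies the lattice maximal operator to $|f|^2$,
and under our hypothesis this operator need not be bounded on $L^s_Y$. We
use a martingale argument instead, in which the only maximal function is
on the dual side.

The first step is Rubio de Francia's Whitney decomposition \cite{RdF};
compare \cite[Section~2]{PSX}. We write $T_m$ for the Fourier multiplier
with symbol $m$, and $m'(n)=m(n+1)-m(n)$.

\begin{lemma}\label{lem:Whitney}
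Given $\{I_j\}$, there are finitely many functions $m_\nu:\Z\to[0,1]$ and
integers $k_\nu\geq0$ such that
\begin{itemize}
\item[(i)] no integer lies in the supports of more than six of the $m_\nu$;
\item[(ii)] the support of $m_\nu$ has diameter at most $2^{k_\nu}$, and
  $|m_\nu'|\leq4\cdot2^{-k_\nu}$;
\item[(iii)] $\Norm{Gf}{L^p_{\Rad X}}^2\leq
  C\Norm{\sum_\nu|T_{m_\nu}f|^2}{L^s_Y}$, where $C$ depends only on $X$
  and $p$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $I_j=[a_j,b_j)$ with integer endpoints. Put $\alpha_j=a_j-\frac12$,
$\beta_j=b_j-\frac12$ and $\mu_j=\frac12(\alpha_j+\beta_j)$. We treat the
left halves $(\alpha_j,\mu_j]$; the right halves are handled by
reflection. Consider the nonempty intervals among
\[
  J_{jk}=(\alpha_j,\mu_j]\cap[\alpha_j+2^{k-1},\alpha_j+2^k),\qquad k\geq0.
\]
The dyadic Littlewood--Paley pieces of
$\sum_j\radem_je_{-a_j}S_{(\alpha_j,\mu_j]}f$ are the functions
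$\sum_j\radem_je_{-a_j}S_{J_{jk}}f$. Bourgain's two-sided
Littlewood--Paley inequality \cite{Bou}, in the UMD lattice
$X(\ell^2)\simeq\Rad X$, therefore gives
\[
  \BNorm{\sum_j\radem_jS_{(\alpha_j,\mu_j]}f}{L^p_{\Rad X}}^2
  \leq C\BNorm{\sum_{j,k}|S_{J_{jk}}f|^2}{L^s_Y}.
\]

For $\nu=(j,k)$, let $k_\nu=k$ and
$m_\nu(n)=(1-2^{2-k}\dist(n,J_{jk}))_+$. Then (ii) holds. Since
$2^{k-1}\leq\mu_j-\alpha_j=\beta_j-\mu_j$, the support of $m_\nu$ lies in
$I_j\cap(\alpha_j+2^{k-2},\alpha_j+2^{k+1})$. So the left halves
contribute at most three to the count in (i). Finally,
$S_{J_{jk}}=S_{J_{jk}}T_{m_\nu}$, and in a UMD space the projections onto
intervals may be removed from a Rademacher sum
\cite[Lemma~3.1]{HTY}. With \eqref{eq:Maurey}, this gives (iii).
\end{proof}

Put
\[
  u_k=\sum_{\nu:\,k_\nu=k}|T_{m_\nu}f|^2.
\]
Let $P_k$ be convolution with the Poisson kernel
$(1-\rho_k^2)/|1-\rho_ke_1|^2$, where $\rho_k=\exp(-2^{-k})$. Note that
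$P_k=P_{k+1}P_{k+1}$.

\begin{lemma}\label{lem:Poisson}
With an absolute constant $C$, the inequalities
\begin{equation}\label{eq:Poisson}
  P_l\Big(\sum_{k\geq l}u_k\Big)\leq CP_l|f|^2,\qquad u_l\leq CP_lP_lu_l
\end{equation}
hold in the order of $Y$, at every point of $\T$ and for every $l\geq0$.
\end{lemma}

\begin{proof}
We may assume that $f$ is scalar-valued. By translation invariance, it is
enough to prove the first inequality at $t=0$. Let $\rho=\rho_l$ and
$h=f/(1-\rho e_1)$. From $T_m(e_1h)=e_1T_{m(\cdot+1)}h$ we obtain
\[
  \frac{T_mf}{1-\rho e_1}=T_mh-\frac{\rho e_1}{1-\rho e_1}\,T_{m'}h.
\]
Since $|1-\rho e_1|\geq1-\rho\geq2^{-l-1}$, Parseval's identity gives
\[
  \sum_{k_\nu\geq l}\BNorm{\frac{T_{m_\nu}f}{1-\rho e_1}}{L^2}^2
  \leq2\sup_{n\in\Z}\sum_{k_\nu\geq l}
     \big(m_\nu(n)^2+4^{l+1}m_\nu'(n)^2\big)\,\Norm{h}{L^2}^2
  \leq C\Norm{h}{L^2}^2,
\]
by (i) and (ii). Multiplying by $1-\rho^2$, we get the first inequality.

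By (ii), $u_l$ is a nonnegative trigonometric polynomial of degree at
most $2^l$. It is thus reproduced by a de la Vall\'ee Poussin kernel $V$
with $|V(t)|\leq C\min(2^l,2^{-l}t^{-2})$ for $|t|\leq\frac12$. This
bound is at most a constant times the kernel of $P_lP_l$, whence
$u_l\leq|V|*u_l\leq CP_lP_lu_l$.
\end{proof}

Next comes a lattice version of a lemma of A.~M.\ Garsia \cite{Garsia}.
Inequality \eqref{eq:HL} remains true for the conditional expectations of
any filtration; see \cite[Lemma~3.4]{DKK}. Indeed, a filtration of finite
$\sigma$-algebras with dyadic rational transition probabilities can be
realized along a subsequence of the dyadic one, and the general case
follows by approximation.

\begin{lemma}\label{lem:Garsia}
Let $\Exp_0,\ldots,\Exp_n$ be the conditional expectations of a
filtration on a probability space. Let $A_0,\ldots,A_n,B$ be nonnegative
$s$-integrable $Y$-valued random variables such that $A_l=\Exp_lA_l$ and
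$\Exp_l\sum_{k\geq l}A_k\leq\Exp_lB$ for every $l$. Then
$\Norm{\sum_kA_k}{s}\leq C\Norm{B}{s}$.
\end{lemma}

\begin{proof}
Let $v\geq0$ be an $s'$-integrable $Y^*$-valued random variable. Put
$v_k=\bigvee_{l\leq k}\Exp_lv$ and $v_{-1}=0$. The increments
$v_l-v_{l-1}$ are nonnegative and adapted, so
\[\begin{split}
  \Exp\Big\langle\sum_kA_k,v\Big\rangle
  &\leq\sum_k\Exp\pair{A_k}{v_k}
   =\sum_l\Exp\Big\langle\sum_{k\geq l}A_k,\,v_l-v_{l-1}\Big\rangle\\
  &\leq\sum_l\Exp\pair{B}{v_l-v_{l-1}}=\Exp\pair{B}{v_n}
   \leq C\Norm{B}{s}\Norm{v}{s'}.
\end{split}\]
The last step is the Hardy--Littlewood property of $Y^*$. Now take the
supremum over $v$.
\end{proof}

It remains to realize the operators $P_k$ as conditional expectations.
Let $n=\max k_\nu$. Take independent $\T$-valued random variables
$\xi_0,\eta_1,\ldots,\eta_n,\eta$, where $\xi_0$ is uniform, the density
of $\eta_k$ is the kernel of $P_k$, and that of $\eta$ is the kernel of
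$P_n$. Set
\[
  \xi_k=\xi_0+\eta_1+\dots+\eta_k,\qquad \xi=\xi_n+\eta,
\]
and let $\Exp_k$ denote conditioning on $\xi_0,\ldots,\xi_k$. The $\xi_k$
and $\xi$ are uniformly distributed. The difference $\xi-\xi_k$ is
independent of $\xi_0,\ldots,\xi_k$, and its density is the even kernel
of $P_{k+1}\cdots P_nP_n=P_k$. Hence, for integrable $\phi$,
\[
  \Exp_k\phi(\xi)=P_k\phi(\xi_k),\qquad
  \Exp\big(\phi(\xi_k)\,\big|\,\xi\big)=P_k\phi(\xi).
\]
Put $A_k=\Exp_ku_k(\xi)=P_ku_k(\xi_k)$. The first inequality in
\eqref{eq:Poisson} is the hypothesis of Lemma \ref{lem:Garsia} with
$B=C|f(\xi)|^2$. The second one gives
$\sum_ku_k(\xi)\leq C\,\Exp(\sum_kA_k\,|\,\xi)$. Consequently
\[
  \BNorm{\sum_ku_k}{L^s_Y}\leq C\BNorm{\sum_kA_k}{s}
  \leq C\big\||f|^2\big\|_{L^s_Y}=C\Norm{f}{L^p_X}^2.
\]
By Lemma \ref{lem:Whitney}(iii), $X$ has $\LPR{p}$.

\section{Proof of Theorems \ref{thm:lattice} and \ref{thm:general}}
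\label{sec:general}

No lattice structure is used in the lemmas below, and $|\cdot|$ applied
to a vector now means its norm. For an arc $Q\subset\T$, we denote by
$\lambda Q$ the concentric arc of length $\min(\lambda|Q|,1)$. We put
\[
  \ave{f}{r,Q}=\Big(\frac1{|Q|}\int_Q|f|^r\Big)^{1/r},\qquad
  M_rf(t)=\sup_{Q\ni t}\ave{f}{r,Q},\qquad M=M_1.
\]
As before $I_j=[a_j,b_j)$, so that $S_{I_j}$ has the kernel
$(e_{b_j}-e_{a_j})/(e_1-1)$. No constant depends on the intervals.

Type $2$ enters through a known form of Bessel's inequality; compare
\cite[Section~4]{PSX}.

\begin{lemma}\label{lem:Bessel}
Let $X$ have type $2$ and let $h\in L^2_X$. Then
\begin{equation}\label{eq:short}
  |Gh(t)|\leq C\max_j|I_j|^{1/2}\,\Norm{h}{L^2_X},\qquad t\in\T.
\end{equation}
If $P$ is an arc and the integers $c_j$ are at mutual distances at least
$1/(2|P|)$, then
\begin{equation}\label{eq:separated}
  \Big|\sum_j\radem_j\int_Pe_{-c_j}h\Big|\leq C|P|\,\ave{h}{2,P}.
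\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\sum_j|\int\kappa_j\phi|^2\leq B^2\Norm{\phi}{L^2}^2$ for
all scalar $\phi$, and let $h=\sum_i1_{U_i}x_i$ with disjoint sets $U_i$.
The covariance of the Gaussian sum $\sum_j\gamma_j\int\kappa_jh$ is then
dominated by that of $B\sum_i\gamma_i|U_i|^{1/2}x_i$. Covariance
domination and type $2$ give
$|\sum_j\radem_j\int\kappa_jh|\leq CB\Norm{h}{L^2_X}$, and this extends
to all $h$ by density.

So only the scalar case has to be checked. There \eqref{eq:short} follows
from the Cauchy--Schwarz inequality and Parseval's identity, while
\eqref{eq:separated} is dual to the classical bound
$\int_P|\sum_jz_je_{c_j}|^2\leq C|P|\sum_j|z_j|^2$; see \cite{MV}.
\end{proof}

The following is an inequality of Cotlar type.

\begin{lemma}\label{lem:Cotlar}
Let $X$ have type $2$. For every $f\in L^2_X$, every arc $Q$ and all
$t,t_0\in Q$,
\[
  |G(f1_{\T\setminus3Q})(t)|
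  \leq C\big(MGf(t_0)+M_2f(t_0)+\ave{G(f1_{3Q})}{1,Q}\big).
\]
\end{lemma}

\begin{proof}
Let $f_0=f1_{3Q}$ and $f_1=f-f_0$. Write $G=G^{\rm s}+G^{\rm l}$, where
$G^{\rm s}$ collects the short intervals, those with $|I_j|\leq4/|Q|$,
and $G^{\rm l}$ the long ones.

We begin with the short intervals. By \eqref{eq:short},
$|G^{\rm s}f_0(t)|\leq CM_2f(t_0)$, so it is enough to bound
$G^{\rm s}f(t)$. For $n\geq0$ let $L_n=2^{2-n}/|Q|$ and
\[
  g_n=\sum_{j:\,L_n/2<|I_j|\leq L_n}\radem_je_{-a_j}S_{I_j}f,
  \qquad g=\sum_ng_n.
\]
Then $|g_n|\leq2|Gf|$, $|g|\leq2|Gf|$ and $|G^{\rm s}f|\leq2|g|$. The
polynomial $g_n$ has degree at most $L_n$, so it is reproduced by
convolution on $\R$ with $L_n\psi(L_n\cdot)$, for a fixed Schwartz
function $\psi$. Differentiating this formula, we see that the derivative
of $g_n$ is bounded by $CL_nMg_n(t_0)$ within the distance
$4/L_n\geq|Q|$ of $t_0$. As $Gf$ is continuous, $|Gf(t_0)|\leq MGf(t_0)$.
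Hence
\[
  |G^{\rm s}f(t)|\leq2|g(t_0)|+C\sum_{n\geq0}|Q|L_n\,MGf(t_0)
  \leq C\,MGf(t_0).
\]

From now on $j$ runs over the long intervals. On $Q$ we have
$S_{I_j}f_1=e_{b_j}y_j-e_{a_j}x_j$, where
\[
  x_j(t)=\int_\T\frac{e_{-a_j}(u)f_1(u)}{e_1(t-u)-1}\ud u
\]
and $y_j$ is defined likewise with $b_j$. The $a_j$ are
$4/|Q|$-separated, and so are the $b_j$. Let $Q_n=3\cdot2^nQ$. For
$u\in Q_n\setminus Q_{n-1}$, replacing $t$ by $t_0$ changes
$(e_1(t-u)-1)^{-1}$ by at most $C4^{-n}/|Q|$. Thus \eqref{eq:separated}
gives
\[
  \Big|\sum_j\radem_j\big(x_j(t)-x_j(t_0)\big)\Big|
  \leq C\sum_{n\geq1}2^{-n}\ave{f}{2,Q_n}\leq CM_2f(t_0),
\]
and similarly for the $y_j$. So, on $Q$, the function $G^{\rm l}f_1$
differs by at most $CM_2f(t_0)$ from
\[
  \Phi=\sum_j\radem_j\big(e_{b_j}y_j(t_0)-e_{a_j}x_j(t_0)\big).
\]

Let $\sigma=|\sum_j\radem_jx_j(t_0)|$ and
$\tau=|\sum_j\radem_jy_j(t_0)|$. The mean of $e_{b_j-a_j}$ over $Q$ has
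modulus at most $(\pi|I_j||Q|)^{-1}<\frac14$. Multiplying the $j$th term
of $\Phi$ by $e_{-a_j}$ and averaging over $Q$, we get
$\sigma\leq2\ave{\Phi}{1,Q}+\tau/2$. In the same way,
$\tau\leq2\ave{\Phi}{1,Q}+\sigma/2$. Therefore
$|\Phi(t)|\leq2(\sigma+\tau)\leq16\ave{\Phi}{1,Q}$, and
\[
  |G^{\rm l}f_1(t)|\leq C\big(\ave{G^{\rm l}f_1}{1,Q}+M_2f(t_0)\big).
\]
Since $|G^{\rm l}f_1|\leq|Gf|+|Gf_0|$, the proof is complete.
\end{proof}

\begin{lemma}\label{lem:local}
If $X$ has $\LPR{\infty,1}$, then
$\ave{G(f1_{3Q})}{1,Q}\leq C\Norm{f}{L^\infty_X}$ for every dyadic arc $Q$.
\end{lemma}

\begin{proof}
By \cite{HTY}, $X$ has type $2$. Let $\Norm{f}{L^\infty_X}\leq1$ and
$h=f1_{3Q}$. The claim is immediate if $|Q|\geq\frac18$. Otherwise
$N=1/(4|Q|)$ is an integer. Each $I_j$ splits into an interval with
endpoints in $N\Z$, possibly empty, and at most two intervals shorter
than $N$. By \eqref{eq:short}, the latter contribute at most
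$CN^{1/2}|3Q|^{1/2}\leq C$ to $|Gh|$. So we may assume that
$a_j,b_j\in N\Z$.

The function $H=\sum_{i=0}^{N-1}h(\cdot+i/N)$ is bounded by $1$, as its
terms have disjoint supports. Since $GH$ has period $1/N$, the hypothesis
gives $\ave{GH}{1,Q}\leq4\Norm{GH}{L^1}\leq C$. Moreover
$\hat H=N1_{N\Z}\,\hat h$, whence
\[
  S_{I_j}H-S_{I_j}h=\big((e_{b_j}-e_{a_j})R\big)*h,\qquad
  R=\frac{N}{e_N-1}-\frac1{e_1-1}.
\]
For $t\in Q$ and $u\in3Q$ we have $|t-u|\leq1/(2N)$. In this range the
singularities of the two fractions cancel, and $|R(t-u)|\leq CN$. Now
\eqref{eq:separated} with $P=3Q$ shows that $|GH-Gh|\leq C$ on $Q$.
\end{proof}

The next proof uses the random translations of E.~M.\ Stein \cite{Stein}.

\begin{lemma}\label{lem:down}
If $X$ has $\LPR{\infty,1}$, then $q(X)<\infty$ and $X$ has $\LPR{p}$ for
all $p\in(q(X),\infty)$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:inftyq}
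  \Norm{Gf}{L^q}\leq C_q\Norm{f}{L^\infty_X},\qquad 2<q<\infty.
\end{equation}
Let $\Norm{f}{L^\infty_X}\leq1$ and $O_\lambda=\{MGf>\lambda\}$. There is
$\lambda_0\geq1$, depending only on $X$, such that the open set
$O_\lambda$ is not all of $\T$ when $\lambda\geq\lambda_0$. Decompose it
into maximal dyadic arcs. The parent $Q$ of such an arc contains a point
$t_0\notin O_\lambda$. By Lemmas \ref{lem:Cotlar} and \ref{lem:local},
$|Gf|\leq|G(f1_{3Q})|+C_0\lambda$ on $Q$. Using Lemma \ref{lem:local}
once more and summing over the arcs, we get
\[
  \big|\{|Gf|>(C_0+1)\lambda\}\big|\leq\frac C\lambda\,|O_\lambda|,
  \qquad\lambda\geq\lambda_0.
\]
Integration against $\lambda^{q-1}\ud\lambda$ yields
\[
  \Norm{Gf}{L^q}^q\leq C+C\Norm{MGf}{L^{q-1}}^{q-1}
  \leq C+C\Norm{Gf}{L^q}^{q-1}.
\]
The norms are finite because $Gf$ is a trigonometric polynomial, so
\eqref{eq:inftyq} follows.

By \cite{HTY}, $X$ is a UMD space. So it is $K$-convex, $q(X)<\infty$,
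and $X^*$ has type $s$ whenever $1<s<q(X)'$. Fix such an $s$, and regard
$Gf$ as a function with values in $Z=L^2_X(\Omega)$. Then $L^s_{Z^*}$ has
type $s$. The adjoint $G^*$ commutes with translations, and it is bounded
from $L^s_{Z^*}$ to $L^1_{X^*}$ by \eqref{eq:inftyq}.

Suppose that $U=\{|G^*g|>\lambda\}$ has measure $\delta>0$, and let
$N=\lceil1/\delta\rceil$. The union of $N$ independent random translates
of $U$ has expected measure $1-(1-\delta)^N\geq\frac12$. Fix translates
$U+t_i$ whose union has measure at least $\frac12$. On this union,
$\Exp|\sum_i\eps_iG^*g(t-t_i)|\geq\lambda$, where the $\eps_i$ are new
random signs. Thus
\[
  \frac\lambda2\leq\Exp\BNorm{G^*\sum_{i=1}^N\eps_ig(\cdot-t_i)}{L^1_{X^*}}
  \leq CN^{1/s}\Norm{g}{L^s_{Z^*}}
  \leq C\delta^{-1/s}\Norm{g}{L^s_{Z^*}}.
\]
So $G^*$ has weak type $(s,s)$ for all $1<s<q(X)'$. By the Marcinkiewicz
interpolation theorem it has strong type in the same range, and duality
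gives the assertion.
\end{proof}

For weights we use A.~K.\ Lerner's method of sparse domination
\cite{Lerner}. For the scalar square function, sparse bounds are due to
R.~Garg, L.~Roncal and S.~Shrivastava \cite{GRS} and to F.~Di Plinio,
M.~Fl\'orez-Amatriain, I.~Parissis and L.~Roncal \cite{DFPR}.

\begin{lemma}\label{lem:up}
Let $X$ have $\LPR{r}$, where $2\leq r<\infty$. Then $X$ has
$\LPR{\infty}$, and it has $\LPR{p}(w)$ for all $p\in(r,\infty)$ and
$w\in A_{p/r}$.
\end{lemma}

\begin{proof}
Let $f\in L^r_X$; this space contains $L^p_X(w)$. For a dyadic arc $Q$,
put $f_Q=f1_{3Q}$ and
\[
  U=\big\{t\in Q:\ MGf_Q(t)+M_rf_Q(t)>C_1\ave{f}{r,3Q}\big\}.
\]
Both $MG$ and $M_r$ have weak type $(r,r)$, so $|U|\leq|Q|/8$ for a
suitable $C_1$. Call the maximal dyadic arcs $P\subset Q$ with
$|P\cap U|>|P|/4$ the successors of $Q$. They cover $U$ up to a null set,
and their total length is at most $|Q|/2$. By maximality,
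$|P\cap U|\leq|P|/2$, so each $P$ contains a point $t_0\notin U$.

Apply Lemma \ref{lem:Cotlar} to $f_Q$, $P$ and $t_0$. Here
$f_Q1_{3P}=f_P$, and $\ave{Gf_P}{1,P}\leq CM_rf_Q(t_0)$ by $\LPR{r}$. We
obtain
\[
  |Gf_Q|\leq C\ave{f}{r,3Q}+\sum_P1_P|Gf_P|\quad\text{a.e.\ on }Q.
\]
Iterating from $Q=\T$, we arrive at
\[
  |Gf|\leq C\sum_{Q\in\mathcal S}\ave{f}{r,3Q}1_Q\quad\text{a.e.},
\]
where the $n$th generation of $\mathcal S$ has total length at most
$2^{-n}$. For bounded $f$, the set
$\{|Gf|>Cn\Norm{f}{L^\infty_X}\}$ thus has measure at most $2^{-n}$. This
is $\LPR{\infty}$.

Removing from each $Q\in\mathcal S$ its successors leaves disjoint sets
of measure at least $|Q|/2$. Hence, for $g\geq0$,
\[
  \int_\T|Gf|\,g\leq C\int_\T M_rf\cdot Mg
  \leq C\Norm{f}{L^p_X(w)}\Norm{g}{L^{p'}(w^{1-p'})},
\]
by Muckenhoupt's theorem, since $w\in A_{p/r}\subset A_p$. This is
$\LPR{p}(w)$.
\end{proof}

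If $p>r_0$ and $w\in A_{p/r_0}$, then $w\in A_{p/r}$ for some
$r\in(r_0,p)$. So by Lemma \ref{lem:up}, a space that has $\LPR{r}$ for
all $r\in(r_0,\infty)$, where $r_0\geq2$, has $\LPR{p}(w)$ for all
$p\in(r_0,\infty)$ and $w\in A_{p/r_0}$.

In Theorem \ref{thm:general}, each condition implies the next one, either
trivially or by Lemma \ref{lem:up}. The last implies the first by Lemma
\ref{lem:down} and the preceding remark with $r_0=q(X)$.

In Theorem \ref{thm:lattice}, the first condition implies the second by
Section \ref{sec:suff} and the same remark with $r_0=2$. The second
clearly implies the third. By Theorem \ref{thm:general}, the last three
conditions are equivalent and imply $\LPR{p}$ for some $p\in(2,\infty)$.
Lemma \ref{lem:HLnec} then gives the first condition.

\section{Complements and remaining questions}\label{sec:remarks}

The first condition of Theorem \ref{thm:lattice} was phrased for
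comparison with \cite{HTY}. It can be shortened: \emph{a Banach lattice
has $\LPR{p}$, $2<p<\infty$, if and only if it is $2$-convex and
$(X_{(2)})^*$ has the Hardy--Littlewood property.} This is a consequence
of the next lemma.

\begin{lemma}
Let $X$ be a $2$-convex Banach lattice, and let $Y=X_{(2)}$. If $Y^*$ has
the Hardy--Littlewood property, then $X$ is a UMD space with type $2$.
\end{lemma}

\begin{proof}
Let $f=E_nf$ be $X$-valued, let $g$ be a dyadic martingale transform of
$f$ by signs, and let $v=E_nv\geq0$ be $Y^*$-valued. Write
$\mathcal Mv=\bigvee_{k\leq n}E_kv$, and let $C$ be the constant in
\eqref{eq:HL} for $s=2$. Rubio de Francia's iteration
$V=\sum_{i\geq0}(2C)^{-i}\mathcal M^iv$ gives $V\geq v$ with
$\Norm{V}{L^2}\leq2\Norm{v}{L^2}$ and $\mathcal MV\leq2CV$.

On the ideal $C(K)$ generated by the values of $|f|^2$, the finitely many
values of $V$ act as positive measures. At almost every point of $K$,
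their densities with respect to their sum form a dyadic $A_1$ weight with
constant at most $2C$. The scalar weighted $L^2$ bound for martingale
transforms thus gives
$\int\pair{|g|^2}{v}\leq C'\int\pair{|f|^2}{V}$. Hence
$\Norm{g}{L^4_X}\leq C''\Norm{f}{L^4_X}$, and $X$ is UMD. In particular
$X$ has finite cotype, and a $2$-convex lattice with finite cotype has
type $2$.
\end{proof}

As an illustration, $\ell^a(\ell^b)$ has $\LPR{p}$ for one, and then for
all, $p\in(2,\infty)$ exactly when either $2<a<\infty$ and
$2\leq b<\infty$, or $a=b=2$. Type $2$ forces $2\leq a,b<\infty$, and the
case $a=2$ is decided by Theorem \ref{thm:two}. For $a>2$, the lattice
$\ell^{(a/2)'}(\ell^{(b/2)'})$ has the Hardy--Littlewood property by the
Fefferman--Stein inequalities.

Two questions remain for spaces that are not lattices. We do not know
whether $q(X)$ can be replaced by $2$ in Theorem \ref{thm:general}. Nor
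do we have a geometric description of the spaces that satisfy the
conditions of that theorem. In particular, the Schatten class $S^q$,
$2<q<\infty$, fails $\LPR{2}$ by Theorem \ref{thm:two}, but our results
do not decide whether it has $\LPR{p}$ for some $p>2$.

\end{document}
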